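\documentclass[12pt]{scrartcl}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}
\addtokomafont{disposition}{\rmfamily}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\spl}{\mathfrak{sp}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\Ff}{\mathrm{F}_4}
\newcommand{\Gt}{\mathrm{G}_2}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\PSO}{\mathrm{PSO}}
\newcommand{\SU}{\mathrm{SU}}
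\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\DeclareMathOperator{\Cas}{Cas}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Id}{Id}

\title{Stability of All Normal Homogeneous Einstein Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We determine the linear stability type, with respect to the Einstein--Hilbert action, of every simply connected, non-symmetric, normal homogeneous Einstein manifold of positive scalar curvature. In particular we obtain infinite families of stable non-symmetric Einstein metrics of positive scalar curvature.

\medskip
\noindent\textit{Mathematics Subject Classification} (2020): 53C24, 53C25, 53C30

\medskip
\noindent\textit{Keywords:} Einstein metrics, Stability, Isotropy irreducible spaces, Killing tensors
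\end{abstract}

\section{Introduction}

A Riemannian metric $g$ on a closed manifold $M$ with $\Ric_g=Eg$ is a critical point of the total scalar curvature among metrics of the same volume. Up to diffeomorphisms and conformal changes, the Hessian at $g$ lives on the tt-tensors, the symmetric $2$-tensors with vanishing trace and divergence. There it is a negative multiple of $\Delta_L-2E$, where $\Delta_L$ is the Lichnerowicz Laplacian. We call $g$ \emph{stable}, \emph{neutrally stable} or \emph{unstable} according as the least eigenvalue of $\Delta_L$ on tt-tensors is greater than, equal to or less than $2E$. Eigentensors for $2E$ are the \emph{infinitesimal Einstein deformations}. If $g$ is invariant under a transitive group $G$ and only invariant tensors are admitted, one speaks of \emph{$G$-stability}.

The symmetric spaces of compact type were treated by Koiso \cite{Koiso80}, and his remaining cases in \cite{SW22,S22}. The first stable non-symmetric example with $E>0$ was $\E_7/\PSO(8)$, due to Schwahn, Semmelmann and Weingart \cite{SSW}. It belongs to the normal homogeneous Einstein manifolds $G/H$. For simple $G$ the non-symmetric ones consist of the isotropy irreducible spaces of Manturov, Wolf \cite{Wolf} and Kr\"amer, which form ten infinite families and $33$ isolated cases, and the isotropy reducible spaces of Wang and Ziller \cite{WZ}. The $G$-stability of the latter was determined, up to a few cases, by E.~Lauret, J.~Lauret and Will \cite{L1,L2,LL}. Schwahn \cite{S24} examined both lists by computer and found $112$ stable spaces (in the count of \cite{LT}). His method reaches finitely many members of each family and leaves many small spaces undecided. For non-simple $G$ there is no classification of the normal Einstein metrics. Guti\'errez and J.~Lauret \cite{GL} showed that most of the known standard ones are unstable.

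In this article we decide all cases. Groups are named up to finite coverings, and the embeddings are those of \cite{Wolf,WZ}.

\begin{thm}[Classification]\label{main}
Let $(M=G/H,g)$ be a simply connected normal homogeneous Einstein manifold with $E>0$, where $G$ is compact, connected and acts almost effectively. Suppose that $(M,g)$ is not isometric to a symmetric space.
\begin{enumerate}[(i)]
\item If $\g$ is not simple, then $g$ is unstable, and even $G$-unstable.
\item If $\g$ is simple and the isotropy representation is irreducible, then $g$ is unstable on
\[\Sp(2)/\SU(2),\qquad\Sp(7)/\Sp(3),\qquad\Sp(r)/\Sp(1)\SO(r)\quad(3\le r\le9),\]
neutrally stable on $\Sp(10)/\SU(6)$, and stable in all other cases. The infinitesimal Einstein deformations of $\Sp(10)/\SU(6)$ form the $189$-dimensional real form of $\Lambda^2_0\C^{20}$.
\item If $\g$ is simple and the isotropy representation is reducible, then $g$ is stable on $\SO(r^2)/\SO(r)^2$ for $r\ge3$, on $\SO(4r^2)/\Sp(r)^2$ for $r\ge2$, and on the quotients of
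\begin{align*}
\E_6&\text{ by }T^6,\ \SO(3)^3,\qquad\E_7\text{ by }T^7,\ \SU(2)^7,\ \PSO(8),\\
\E_8&\text{ by }T^8,\ \SU(2)^8,\ \SO(3)^4,\ \SU(3)^2,\ \SU(3)^4,\ \SO(5),\ \SO(5)^2,\\
&\phantom{\text{ by }}\SO(9),\ \Spin(9),\ \SU(5)^2,\ \Spin(8)^2.
\end{align*}
It is neutrally stable on $\SO(2r)/T^r$ for $r\ge4$ and on $\E_6/\SU(2)\SO(6)$, where all infinitesimal Einstein deformations are invariant. It is unstable in all other cases.
\end{enumerate}
\end{thm}

To our knowledge these are the first infinite families of stable non-symmetric Einstein metrics with $E>0$. The instability of the Berger space $\Sp(2)/\SU(2)$ was proved in \cite{SWW}, by means of Killing tensors, and the instability in (iii) is taken from \cite{LL}.

On each stable space of Theorem~\ref{main} the first nonzero eigenvalue of the Laplacian on functions exceeds $2E$, by a theorem of E.~Lauret and Tolcachier \cite{LT}. A stable metric is a local maximum of the Yamabe functional, and by Kr\"oncke \cite{K20} these two properties imply dynamical stability. We therefore obtain:

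\begin{cor}
The stable metrics of Theorem~\ref{main} are linearly stable for Perelman's $\nu$-entropy and dynamically stable under the normalized Ricci flow.
\end{cor}

Section~\ref{sec:prelim} fixes the notation. Part (i) is proved in Section~\ref{sec:nonsimple}, without any classification. In Section~\ref{sec:est} we supplement the estimate $\Delta_L\ge2q(R)$ used in \cite{SSW} by a second one. It bounds $\Delta_L$ in terms of Laplace eigenvalues on functions, except in the direction of products of Killing fields. Sections~\ref{sec:class} and~\ref{sec:exc} apply both estimates to the classical and the exceptional groups. No computer calculations are needed.

\section{Preliminaries}\label{sec:prelim}

\subsection{The Lichnerowicz Laplacian}

We write $\Delta_L=\nabla^*\nabla+q(R)$, where $q(R)$ is the standard curvature endomorphism. For a symmetric $2$-tensor $h$ put $\sigma(h):=6\|\operatorname{sym}\nabla h\|^2_{L^2}$. This nonnegative quadratic form vanishes exactly on the Killing tensors, among which are the symmetric products of Killing fields. If $h$ is divergence-free, then \cite[Prop.~6.2]{HMS}
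\begin{equation}\label{weitz}
\big((\Delta_L-2q(R))h,h\big)_{L^2}=\tfrac12\sigma(h).
\end{equation}

\subsection{Normal homogeneous spaces}

Let $g$ be induced by an invariant inner product $Q=\langle\cdot,\cdot\rangle$ on $\g=\h\oplus\m$. All Casimir operators are formed with $Q$ or its restriction to $\h$, and $\pr$ is the orthogonal projection to tensors over $\m$. The tensor $\A_XY=[X,Y]_\m$ is totally skew, and $\nabla=\bar\nabla+\frac12\A$, where $\bar\nabla$ is the canonical connection. We let $\A_X$ act on tensors as a derivation and put $\A^*\A=-\sum_i\A_{e_i}^2$ for an orthonormal basis $(e_i)$ of $\m$. By \cite[Cor.~3.2, Lem.~3.3]{SSW}, on $\Sym^p\m$ we have
\begin{equation}\label{ssw}
q(R)=\Cas^\h+\tfrac14\A^*\A,\qquad\A^*\A=\pr\Cas^\g_{\Sym^p\g}-\Cas^\h-\operatorname{Der}_{\Cas^\h_\m},
\end{equation}
where $\operatorname{Der}$ denotes extension as a derivation. For $p=1$ this gives $4\Ric=\pr\Cas^\g_\g+2\Cas^\h_\m$. Invariant symmetric $2$-tensors are divergence-free Killing tensors, and $\Delta_L=\frac12\A^*\A$ on them.

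\subsection{Fourier modes}

We call an irreducible $H$-module a \emph{type}, and often denote modules by their dimension. A $G$-module is \emph{spherical} if it has a nonzero $H$-invariant vector. Let $(V_\gamma,\rho)$ be an irreducible $G$-module with Casimir constant $\Cas_\gamma$. By the Peter--Weyl theorem, the trace-free symmetric $2$-tensors in the \emph{mode} $\gamma$ are the functions $x\mapsto(\lambda\rho(x)\otimes\Id)F$ on $G$ and their sums, where
\[\lambda\in V_\gamma^*,\qquad F\in(V_\gamma\otimes\Sym^2_0\m)^H.\]
Invariant operators and quadratic forms act on the \emph{coefficient} $F$. In particular $\bar\nabla_X$ acts as $\rho(X)\otimes\Id$. Stability can be tested mode by mode, and inequalities between operators will refer to the quadratic forms on the coefficients. A mode occurs only if $H\cap Z(G)$ acts trivially on $V_\gamma$. If $V_\gamma$ has no type in common with $\m$, then all its coefficients are tt.

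The Casimir constants and branching rules used below are standard; see \cite{MP}.

\section{Non-simple groups}\label{sec:nonsimple}

Suppose that $g$ is Einstein, scaled so that $4E=1$, and that $\g$ is not simple. Write $\g=\g_1\oplus\dots\oplus\g_l$, $l\ge2$, as the sum of its simple ideals and, if nonzero, its centre. Let $\pi_i$ be the projection to $\g_i$, and let $\beta_1\ge\dots\ge\beta_l\ge0$ be the values of $\Cas^\g_\g$ on the $\g_i$. Put
\[h_i=\pr\pi_i|_\m,\qquad m_i=\tr h_i,\qquad f_{ij}=\tr(h_ih_j),\qquad s_{ij}=\beta_i+\beta_j.\]
The $h_i$ are invariant and positive semidefinite with sum $\Id$. Hence $f_{ij}\ge0$ and $\sum_jf_{ij}=m_i$. Moreover $m_i>0$, since $\g_i\not\subset\h$. The Einstein equation reads
\begin{equation}\label{einst}
2\Cas^\h_\m=\Id-\textstyle\sum_j\beta_jh_j.
\end{equation}

\begin{lem}\label{twoid}
For every $i$,
\[\tfrac12|\A h_i|^2=\sum_{j\ne i}(s_{ij}-1)f_{ij},\qquad\sum_{j\ne i}s_{ij}f_{ij}\le(1-\beta_i)m_i.\]
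\end{lem}

\begin{proof}
Write $h=h_i$ and $\pi=\pi_i$. The map $\phi=\pi-h:\m\to\h$ is equivariant, and $\phi^*\phi=h-h^2$. As $\pi$ commutes with $\ad\g$, for $X,Y,Y'\in\m$ we have
\[\langle[\A_X,h]Y,Y'\rangle=\langle X,[Y,\phi Y']+[Y',\phi Y]\rangle.\]
Sum over orthonormal bases, with $Y,Y'\in\m$ and $Z,Z'\in\h$. Then $\sum|[Y,\phi Y']|^2=\tr\phi^*(\Cas^\g-\Cas^\h)\phi$, and by equivariance
\[\sum\langle[Y,\phi Y'],[Y',\phi Y]\rangle=\sum\langle[\phi^*Z,Z'],[\phi^*Z',Z]\rangle=-\tr\phi^*\Cas^\h\phi.\]
Thus $\frac12|\A h|^2=\tr\phi^*(\Cas^\g-2\Cas^\h)\phi$. From $\phi=\pi-h$ and (\ref{einst}) we get
\begin{align*}
\tr\phi^*\Cas^\g\phi&=\beta_i\tr(h-2h^2)+\textstyle\sum_j\beta_j\tr(h^2h_j),\\
2\tr\phi^*\Cas^\h\phi&=\tr\big((h-h^2)(\Id-\textstyle\sum_j\beta_jh_j)\big).
\end{align*}
Subtracting gives the first claim.

Choose an orthonormal basis $(Z_a)$ of $\h$ such that $\pi Z_a=\sqrt{\lambda_a}\,Y_a$, where the $Y_a$ with $\lambda_a\ne0$ are orthonormal and the others are zero. Using $2\lambda_a\lambda_b\le\lambda_a^2+\lambda_b^2$ we find
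\[\tr(h\Cas^\h_\m)=\sum_{a,Y}|\pi[Z_a,Y]|^2=\beta_i\sum_a\lambda_a-\sum_{a,b}\lambda_a\lambda_b|[Y_a,Y_b]|^2\ge\beta_i\sum_a(\lambda_a-\lambda_a^2).\]
The last sum equals $\tr\phi\phi^*=\sum_{j\ne i}f_{ij}$. Inserting (\ref{einst}) gives the second claim.
\end{proof}

\paragraph{Proof of Theorem~\ref{main}(i).}
Let $h_i^0$ be the trace-free part of $h_i$. By Lemma~\ref{twoid},
\begin{equation}\label{sum}
\sum_i\frac2{m_i}\big\langle(\Delta_L-2E)h_i^0,h_i^0\big\rangle=\sum_ir_i-(l-1),\qquad r_i:=\frac1{m_i}\sum_{j\ne i}(2s_{ij}-1)f_{ij}.
\end{equation}
The lemma also shows that $\beta_i\le1$. If $t\ge\frac12$ and $s_{ij}\le t$ for all $j\ne i$, then $2s_{ij}-1\le(2-\frac1t)s_{ij}$, and so $r_i\le(1-\beta_i)(2-\frac1t)$. Taking $t=1+\beta_i$ gives $r_i\le1$ for all $i$. Let $s=s_{12}$, the largest of the $s_{ij}$ with $i\neq j$. If $s\le\frac12$, then $r_1+r_2\le0$. Otherwise
\[r_1+r_2\le(2-s)\Big(2-\frac1s\Big)=1-\frac{2(s-1)^2}s.\]
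So (\ref{sum}) is negative, and $g$ is $G$-unstable, unless $s=1$.

Let $s=1$. The first identity of Lemma~\ref{twoid} forces $\A h_i=0$, hence $\Delta_Lh_i^0=0$. If $g$ is not $G$-unstable, then $h_i=t_i\Id$ with $t_i>0$. Now all $f_{ij}$ are positive, so $s_{ij}=1$ for $i\ne j$, and the inequality of the lemma becomes $\beta_i\le t_i$. Thus $t_1+t_2\ge1$ and $l=2$. Since $0<t_i<1$, we have $\m\cap\g_i=0$, that is, $\pi_i\h=\g_i$. Then $\h\cap\g_i$ is an ideal of $\g$ and vanishes. So $\h$ is the graph of an isomorphism $\g_1\to\g_2$, and $M$ is a simple Lie group with a bi-invariant metric. This was excluded.\qed

\section{Casimir formulae and estimates}\label{sec:est}

From now on $G$ is simple and simply connected, $H$ is connected and $g$ is Einstein. We scale $Q$ so that the long roots have squared length $2$, and put
\[N=\Cas^\g_\g,\quad c=\Cas^\h_\m,\quad\alpha=N-2c,\quad\Theta=N+4c,\quad k=\dim\h,\quad\eta=\frac k{\dim\g}.\]
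Then $4E=N+2c$, $\A^*\A=\alpha$ on $\m$, and $\tr_\h\Cas^\h=Nk-c\dim\m$. The module $\Sym^2\g$ is multiplicity-free with self-dual constituents. Their Casimir constants are listed in Table~\ref{tab:sym}. The largest is $2N+4$. We denote the least nonzero one by $\mu$ and the corresponding constituent by $S$; it is unique if $\g\ne\so(8)$.

On $\Sym^2_0\m$ let $B=\Cas^\h$ and $K=\pr\Cas^\g_{\Sym^2\g}$. Then $K\ge\mu$, as in the $G$-stability criteria of \cite{LL}. By (\ref{ssw}),
\begin{equation}\label{W}
W:=4(q(R)-E)=\A^*\A+4B-N-2c=K+3B-\Theta.
\end{equation}
On the coefficients of a mode $\gamma$ we consider
\[D=2(\Delta_L-2E),\qquad\X=-\sum_i\rho(e_i)\otimes\A_{e_i},\qquad\widehat C=\Cas^\g_{V_\gamma\otimes\Sym^2\g}.\]

\begin{lem}\label{formulae}
As quadratic forms on the coefficients,
\begin{equation}\label{two}
\widehat C=\Cas_\gamma+K+2\X-2B,\qquad D=\Cas_\gamma+\widehat C+B-\Theta.
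\end{equation}
If $F$ is tt, then
\begin{equation}\label{one}
\langle DF,F\rangle=\langle WF,F\rangle+\sigma(F),\qquad\sigma(F)=2\langle(\Cas_\gamma-2B+\X)F,F\rangle.
\end{equation}
If $F$ has values in a subspace $U\subset\Sym^2_0\m$ with $\A_YU\perp U$ for all $Y\in\m$, then $\langle\X F,F\rangle=0$.
\end{lem}

\begin{proof}
For $Z\in\h$, invariance means $(\rho(Z)\otimes\Id)F=-(\Id\otimes\ad Z)F$. Hence $\nabla^*\nabla=-\sum_i(\rho(e_i)+\frac12\A_{e_i})^2=\Cas_\gamma-B+\X+\frac14\A^*\A$. With (\ref{ssw}) we get
\[\Delta_L=\Cas_\gamma+\X+\tfrac12\A^*\A,\qquad\A^*\A=K-B-2c.\]
The mixed term in $\widehat C$ is $-2\sum\rho(Y)\otimes\ad Y$, summed over an orthonormal basis of $\g$. The part from $\m$ contributes $2\X$, and the part from $\h$ contributes $-2B$. This proves (\ref{two}). Formula (\ref{one}) follows from (\ref{weitz}), and the last claim is clear.
\end{proof}

\begin{rem}
The idea of expressing $\Delta_L$ through $\widehat C$ comes from \cite[Sec.~3]{S24}, where it is credited to Weingart. In the arXiv version of that paper the first order term appears with the opposite sign. The sign can be tested for trivial $H$. The above calculation for vector fields then gives $\Delta_L=\frac12(\Cas_\gamma+\widehat C)$, which has the required value $N/2=2E$ on both left and right invariant fields. We do not use the stability results of \cite{S24}.
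\end{rem}

Let $\ell=\ell_\gamma$ be the least Casimir constant of a nontrivial spherical constituent of $V_\gamma\otimes\Sym^2\g$. These constituents lie in the same coset of the root lattice as $\gamma$. If $V_\gamma\subset\Sym^2\g$, let $\Pi_\gamma$ be the projection onto it, and put
\[p_\gamma=\frac{\tr(\Pi_\gamma\Pi_{\Sym^2\m})}{\dim V_\gamma},\qquad p'_\gamma=\frac{\tr(\Pi_\gamma\Pi_{\Sym^2\h})}{\dim V_\gamma}.\]
For all other $\gamma$ put $p_\gamma=0$.

\begin{prop}\label{key}
On every mode $\gamma\ne0$,
\[D\ge\Cas_\gamma+(1-p_\gamma)\ell_\gamma+B-\Theta.\]
\end{prop}

\begin{proof}
A coefficient $F$ is $H$-invariant, so it has components only in the spherical constituents of $V_\gamma\otimes\Sym^2\g$. A trivial constituent exists only if $V_\gamma\subset\Sym^2\g$. It is then spanned by a unit vector $F_0$, which represents the inclusion, and $|\pr F_0|^2=p_\gamma$. Thus
\[\langle\widehat CF,F\rangle\ge\ell_\gamma\big(|F|^2-|\langle F,F_0\rangle|^2\big)\ge(1-p_\gamma)\ell_\gamma|F|^2.\]
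Now apply (\ref{two}).
\end{proof}

The coefficient $\pr F_0$ describes sums of products of Killing fields, so $\sigma(\pr F_0)=0$.

\begin{lem}\label{plem}
Let $V_\gamma\subset\Sym^2\g$.
\begin{enumerate}[(a)]
\item $1-p_\gamma=2\eta-p'_\gamma\ge\eta$.
\item If $\g=\so(n)$, $n\ge9$, and $V_\gamma=\Lambda^4\C^n$, then $p'_\gamma\le k(k+1)/\big(6\binom n4\big)$.
\item If $\g$ is exceptional and $m=\dim\m$, then
\[p_S=\frac{m(2m+2-N+c)-(2N+4)m/\dim\g}{(2N+4-\mu)\dim S}.\]
\item Let $\g\ne\so(8)$ be classical, with defining module $\C^v$ and $Q=-\varepsilon\tr$, so that $\varepsilon=\frac12$ for $\so(n)$ and $\varepsilon=1$ otherwise. If $\h$ is irreducible on $\C^v$, then
\[p'_S=\frac{t(\h)}{t(\g)},\qquad t(\h):=\frac{k(k-1)}v-\frac\varepsilon4\tr_\h\Cas^\h.\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $P$ be the projection to $\h$. By Schur's lemma the partial trace of $\Pi_\gamma$ is a scalar, so $\tr\Pi_\gamma(P\otimes\Id)=\eta\dim V_\gamma$. Expanding $(\Id-P)\otimes(\Id-P)$ and using $P\otimes P\le P\otimes\Id$ gives (a).

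On $\g\otimes\g$ write $\Cas^\g=2N+2T$, so that
\begin{equation}\label{T}
\langle T(X\otimes Y),X'\otimes Y'\rangle=-\langle[X,X'],[Y,Y']\rangle.
\end{equation}
For a subspace $\mathfrak u\subset\g$ of dimension $u$, the trace of the nonnegative operator $2N+4-\Cas^\g$ over $\Sym^2\mathfrak u$ is therefore $2u(u+1)-\sum|[X,Y]|^2$, summed over an orthonormal basis of $\mathfrak u$. For $\mathfrak u=\h$ this gives (b), since the operator equals $12$ on $\Lambda^4$. For $\mathfrak u=\m$ the sum is $m(N-c)$. This gives (c), since only $S$ and the trivial constituent contribute.

In (d), $\Pi_S$ is a multiple of the map that sends $X\otimes Y$ to the trace-free part of $\frac12(XY+YX)$. Summing the squared norms over a basis of $\h$ that is orthonormal for $-\tr$ gives $k^2/v-\frac\varepsilon4\tr_\h\Cas^\h-k/v$.
\end{proof}

If $\m$ is irreducible, then $\Sym^2_0\m$ has no trivial type. In that case $B>0$ and the mode $0$ does not occur.

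\section{The classical groups}\label{sec:class}

This section treats the isotropy irreducible quotients of classical groups, and the two stable families of Theorem~\ref{main}(iii). The round sphere $\Spin(7)/\Gt$ is excluded by hypothesis, and $\SO(8)/\SU(3)$ is deferred to Section~\ref{sec:exc}.

\subsection{Three families from Jordan algebras}

We treat together
\[\Sp(r)/\Sp(1)\SO(r),\qquad\SU(2r)/\SU(2)\SU(r),\qquad\SO(4r)/\Sp(1)\Sp(r),\qquad r\ge3.\]
Let $d=1,2,4$ respectively. Let $J_0$ be the trace-free Hermitian $r\times r$ matrices over $\R$, $\C$, $\mathbb H$, and let $\fd=\so(r),\su(r),\spl(r)$. Then $\h=\spl(1)\oplus\fd$ and $\m=\spl(1)\otimes J_0$. The operator $\A_{u\otimes x}$ is a fixed multiple of $\ad u\otimes L_x$, where $L_xy$ is the trace-free part of $\frac12(xy+yx)$. We have
\begin{gather*}
N=2dr-2d+4,\qquad c=\frac{dr}2+\frac4r,\qquad\mu=2dr,\\
\Sym^2\m=(1\oplus5)\otimes\Sym^2J_0\ \oplus\ 3\otimes\Lambda^2J_0.
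\end{gather*}
The factors $1,3,5$ contribute $0,\frac4r,\frac{12}r$ to $B$. The modules $J_0$ and $\fd$ contribute $\frac{dr}2$ and $\frac{dr}2+d-2$. The types of $S$ that occur in $\Sym^2\m$ are $(1,J_0)$ and $(3,\fd)$.

Let $x$ run over a basis of $J_0$ that is orthonormal for the trace form. Then $4\sum L_x^2=\alpha$. With $\mathcal M=4\sum L_x\otimes L_x$, the operator $\A^*\A$ equals $2\alpha-2\mathcal M$, $2\alpha-\mathcal M$ and $2\alpha+\mathcal M$ on the parts with first factor $1$, $3$ and $5$. Regard $J_0\otimes J_0$ as $\operatorname{End}J_0$. Then $\mathcal M=\alpha$ on the identity. On derivations $Z\in\fd$ we have $\mathcal M=\alpha/2$, because $[Z,L_x]=L_{Zx}$. Next,
\[[L_x,L_y]=Z_{x,y}-\tfrac1r(x\otimes y-y\otimes x),\]
where $Z_{x,y}=\frac14\ad[x,y]$ is a derivation and $\sum_xZ_{x,y}x=-\frac{dr}4y$. It follows that $\sum_x[L_x,[L_x,L_y]]=(\frac{dr}4+\frac2r)L_y$, so $\mathcal M=\alpha-c$ on the $L_y$. Now (\ref{W}) gives
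\begin{equation}\label{Wtits}
W|_{(1,J_0)}=2d-4,\qquad W|_{(3,\fd)}=\frac\alpha2+4d-8,\qquad W|_{(5,1)}=8-4d+\frac{16}r.
\end{equation}

Assume that $r\ge10$ if $d=1$. The three types in (\ref{Wtits}) then occur once each. Every other type of $\Sym_0^2\m$ is absent from $S$, so by Table~\ref{tab:sym} it has $W\ge3B-(4d-4+\frac{16}r)$. Such a type is either $(5,J_0)$ or has $B\ge d(r-1)$. In both cases $W>0$.

\paragraph{The case $d=2$.}
Here $W\ge0$, with kernel $(1,J_0)$. On this type $\langle\X F,F\rangle=0$, because $\spl(1)$ acts trivially on it and has no invariants in $\m$. So $\sigma(F)=2(\Cas_\gamma-2r)|F|^2$ for tt-coefficients with values in it. No module of $\SU(2r)$ has Casimir constant $2r$. By (\ref{one}) the metric is stable.

\paragraph{The case $d=4$.}
By (\ref{Wtits}), $D>0$ on the mode $S$. For the other modes we use Proposition~\ref{key}, with $\Theta=16r-4+\frac{16}r$ and $B\ge\frac4r$.

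Tensor modes have even degree, as $-\Id\in H$. The modules $\Lambda^2$ and $S$ are not spherical, so $\ell\ge16r-16$. If $V_\gamma\not\subset\Sym^2\g$, then $\Cas_\gamma+\ell\ge24r-20>\Theta$. For the two remaining constituents of $\Sym^2\g$ it suffices that $(16r-16)(1-p_\gamma)+\frac4r>12+\frac{16}r$. For $r\ge4$ this follows from $1-p_\gamma\ge\eta=\frac{2r^2+r+3}{8r^2-2r}$. For $r=3$ and $\Lambda^4$, Lemma~\ref{plem}(b) gives $1-p_\gamma\ge\frac{52}{99}$, which is enough. For $r=3$ and the largest constituent, $44+32\eta>\Theta$.

The spin module is $\bigoplus_{j=0}^r\Sym^{r-j}\C^2\otimes\Lambda^j_0\C^{2r}$, which is not spherical. For odd $r$ the element $(-1,-1)\in\Sp(1)\times\Sp(r)$ acts on it as $-1$ and acts trivially on $\R^{4r}$, so no spinorial mode occurs. For $r\ge4$ the bound (\ref{spinor}) below gives $\Cas_\gamma+\ell\ge r(4r+3)>\Theta$. So the metric is stable.

\paragraph{The case $d=1$.}
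First let $r\ge3$ be arbitrary and consider the mode $S=(1,J_0)\oplus(3,\fd)$. All its coefficients are tt. Let $F_1,F_2$ be the unit coefficients along the two components of $\pr F_0$. Their weights in $\pr F_0$ are read off from the map $X\otimes Y\mapsto XY+YX$ on quaternionic matrices. The squared norms are in the ratio
\[3\sum_{x,y}|L_xy|^2:6\sum_{x,y}\big|\tfrac12[x,y]\big|^2=\alpha:2r.\]
Hence $\sigma(\sqrt\alpha F_1+\sqrt{2r}F_2)=0$. As for $d=2$, we have $\sigma(F_1)=2(\mu-2B)=2r$. These two facts determine the nonnegative form $\sigma$ on the span of $F_1,F_2$. By (\ref{one}) and (\ref{Wtits}), the matrix of $D$ on this span is
\[\begin{pmatrix}2r-2&-\sqrt{2r\alpha}\\-\sqrt{2r\alpha}&\frac32\alpha-4\end{pmatrix},\qquad\alpha=r+2-\frac8r.\]
Its determinant is $r^2-9r-6+\frac{24}r$, which is negative for $3\le r\le9$ and positive for $r\ge10$. So the metric is unstable for $r\le9$.

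Let $r\ge10$. Then $F_1,F_2$ span all coefficients of the mode $S$, so $D>0$ there. We have $W>0$ except on $(1,J_0)$, and this type does not occur in $\g$. For every symplectic group,
\begin{equation}\label{spgap}
\text{root lattice modules of $\spl(n)$ other than $\C$, $S$, $\g$ have $\Cas_\gamma\ge4n-4$.}
\end{equation}
Since $-\Id\in H$ and $S,\g$ are not spherical, the remaining modes have $\Cas_\gamma,\ell\ge4r-4$. Now $\Theta=4r+2+\frac{16}r$ is less than $8r-8$. As $\eta\ge\frac15$, it is also less than $4r+2+\eta(4r-4)$. Proposition~\ref{key} gives stability.

\subsection{The remaining symplectic spaces}

These are the five spaces $\Sp(n)/H$ of Table~\ref{tab:sp}. Here $H$ is simple, and $C_\h$ denotes the Casimir constant of $\h$. The module $S=\Lambda^2_0\C^{2n}$ stays irreducible under $H$, with Casimir constant $b$, and is not isomorphic to $\m$. The highest weight of $\m$ is a multiple of a cominuscule fundamental weight, so $\m\otimes\m$ is multiplicity-free \cite{St}. The coefficients of the mode $S$ are therefore the multiples of $F=\pr F_0$, which is tt.

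Write $F_0=F+F''+F'$ according to $\Sym^2\g=\Sym^2\m\oplus(\h\otimes\m)\oplus\Sym^2\h$. The squared norms are $p=p_S$, $p''=2(\eta-p')$ and $p'=p'_S$. The invariance of $F_0$ gives
\begin{equation}\label{inv}
(\rho(X)+\A_X)F=-\pr(\ad X\cdot F'')\qquad(X\in\m).
\end{equation}
We sum the squared norms over an orthonormal basis of $\m$. Let $a$ be the value of $\A^*\A$ on $F$. Since $\sigma(F)=0$, we have $\X F=(2b-\mu)F$, so the left side gives $(a+3b-\mu)p$.

For the right side, write a value of $F''$ as $\sum_i(Z_i\otimes\phi_i+\phi_i\otimes Z_i)$, with $(Z_i)$ orthonormal in $\h$ and $\phi_i\in\m$. It contributes
\[2(N-C_\h)\sum_i|\phi_i|^2+2\sum_{i,j}\langle[Z_i,\phi_j],[Z_j,\phi_i]\rangle.\]
By the Jacobi identity the last sum is $-\sum\langle[Z_i,Z_j],[\phi_i,\phi_j]\rangle+|\sum[Z_i,\phi_i]|^2$. The second term vanishes since $S\not\cong\m$. By (\ref{T}) the first is $\frac12(b-C_\h-c)\sum|\phi_i|^2$. Solving for $a$ and using (\ref{W}) and (\ref{one}), we find that on the mode $S$
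\begin{equation}\label{Dsp}
D=b-2c-2+\frac{p''}p\Big(2n+2+\frac{b-c-3C_\h}2\Big).
\end{equation}
Lemma~\ref{plem}(d) gives $p'$, and the resulting values of $D$ are in Table~\ref{tab:sp}. They are negative for $n=2,7$, zero for $n=10$ and positive for $n=16,28$.

For $n=10,16,28$ we have $-\Id\in H$ and $\Theta<4n+2$. By (\ref{spgap}), $\ell\ge4n-4$. All other modes thus have $\Cas_\gamma+(1-p_\gamma)\ell\ge4n+2$, so $D>0$ on them.

\subsection{The remaining unitary spaces}

These are the spaces $\SU(n)/H$ with
\begin{itemize}
\item $H=\SU(r)$ acting on $\Lambda^2\C^r$, $r\ge5$, where $c=4\frac{r-1}{r-2}$;
\item $H=\SU(r)$ acting on $\Sym^2\C^r$, $r\ge3$, where $c=4\frac{r+1}{r+2}$;
\item $H=\SU(r)\SU(s)$ acting on $\C^r\otimes\C^s$, $3\le r\le s$, where $c=\frac{2r}s+\frac{2s}r$;
\item $H=\Spin(10)$, $n=16$, and $H=\E_6$, $n=27$, where $c=6$.
\end{itemize}
The Casimir constant of $\h$ is $c-2$ if $\h$ is simple, and is $\frac{2r}s$, $\frac{2s}r$ on the two ideals otherwise. We call $\SU(6)/\SU(3)$, $\SU(9)/\SU(3)^2$ and $\SU(10)/\SU(5)$ \emph{small}. The module $S=\g$ is not spherical, so $\ell\ge4n-4$ on the root lattice.

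\paragraph{Modes other than $S$.}
Let $V_\gamma\not\subset\Sym^2\g$. As $H$ contains a nontrivial scalar, $\C^n$ and its dual do not occur as modes. Neither they nor their alternating and symmetric squares are spherical. So $\Cas_\gamma$ and $\ell$ are at least the Casimir constants $2n-2-\frac4n$ of $\Lambda^2$ and $3n-6-\frac9n$ of $\Lambda^3$. The sum exceeds $\Theta=2n+4c$, except for $\SU(10)/\SU(5)$ and $\SU(6)/\SU(3)$. In these two cases $H$ contains the scalars of order $5$ and $3$. In the first this gives $\Cas_\gamma,\ell\ge\frac{55}2$. In the second it gives $\Cas_\gamma\ge\frac{21}2$ and $\ell\ge\frac{33}2$, as $\Lambda^3\C^6=10\oplus\overline{10}$ is not spherical. Again $\Cas_\gamma+\ell>\Theta$.

The two larger constituents of $\Sym^2\g$ have $\Cas_\gamma\ge4n-4$, which is at least $\Theta$ unless the space is small. For the small spaces $\Theta-(4n-4)=\frac{24}5,2,\frac{16}3$, while $\eta(4n-4)=\frac{32}7,\frac{32}5,\frac{96}{11}$. In the first case we also use $B\ge\frac65$. So $D>0$ by Proposition~\ref{key}.

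\paragraph{The mode $S$.}
For $\Spin(10)$ and $\E_6$ the module $\Lambda^2\C^n$ is irreducible, so the middle constituent of $\Sym^2\g$ is not spherical and $\ell\ge4n$. Lemma~\ref{plem} gives $1-p_S=\frac{16}{51}$ and $\frac{81}{406}$. Since $B\ge4$ on the types of $\g$, Proposition~\ref{key} gives $D>0$.

For the three families, write $F=F_\h+F_\m$ according to $V_\gamma=\h\oplus\m$. The vector fields in this mode are Killing fields, which are orthogonal to divergences. So $F_\h$ and $F_\m$ are tt.

Every invariant in $\m^{\otimes3}$ is fixed by cyclic permutations. For $\m=\su(r)\otimes\su(s)$ this holds in each factor. In the other two families, $\m$ consists of totally trace-free tensors with two upper and two lower indices, symmetric or skew in each pair. The invariants are spanned by the complete contractions that join $j$ upper indices of each tensor to the next tensor and $2-j$ to the previous one, and these are cyclic. Consequently $F_\m\in\Sym^3\m$.

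Let $\langle\A^*\A F_\m,F_\m\rangle=a|F_\m|^2$, with $\A^*\A$ acting on the last two factors. By symmetry $\langle\X F_\m,F_\m\rangle=(a-2\alpha)|F_\m|^2$. As $B=c$ on $F_\m$, we get
\[\langle WF_\m,F_\m\rangle=(a-\alpha)|F_\m|^2=\tfrac12\sigma(F_\m)=\tfrac13|\A F_\m|^2,\]
where in the last term $\A$ acts on all three factors. If this vanishes, $F_\m$ is a parallel cubic form. Since $M$ is irreducible and not symmetric, its holonomy group is transitive on the unit sphere by the Berger--Simons theorem, and so $F_\m=0$. Thus $\langle DF,F\rangle>0$ if $F_\h=0\ne F$.

Since $[\m,\h]\subset\m$, we have $\langle\X F_\h,F_\h\rangle=0$. Put $u^2=\sigma(F_\h)=2\langle(2n-2B)F_\h,F_\h\rangle$ and $w^2=\sigma(F_\m)$. Then $\frac12w^2+\sigma(F)\ge\frac12w^2+(u-w)^2\ge\frac13u^2$. By (\ref{one}),
\begin{equation}\label{suadj}
\langle DF,F\rangle\ge\big\langle\big(K-2n+\tfrac43n+\tfrac53B-4c\big)F_\h,F_\h\big\rangle.
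\end{equation}
Unless the space is small, $\frac43n+\frac53B>4c$ on the ideals of $\h$, and $K\ge2n$ finishes the proof.

For the three small spaces we need $K-2n>\frac{14}5,\frac23,\frac{22}9$ respectively on these types. The copy of $\g$ in $\Sym^2\g$ consists of the maps $\tau_Y:X\mapsto i(XY+YX)_0$, where the subscript denotes the trace-free part. Let $Y$ be a unit vector in a simple ideal of $\h$, and let $P$ be the projection to $\h$. The parallelogram identity gives
\[|\tau_Y|^2=\frac{2(n^2-4)}n,\qquad|\tau_YP|^2=\frac{4(k-1)}n-B.\]
By Table~\ref{tab:sym}, $K\ge4n-4-(2n-4)\Pi_S$. On the type of $Y$ in $\Sym^2\m$ this yields
\[K-2n\ge(2n-4)\Big(1-\frac{|\pr\tau_Y|^2}{|\tau_Y|^2}\Big)=\frac n{n+2}\big(2|\tau_YP|^2-|P\tau_YP|^2\big).\]
For $n=9,10$ the bound $|P\tau_YP|\le|\tau_YP|$ gives $\frac{42}{11}$ and $\frac{44}9$, which suffice. For $n=6$, passing from $\C^3$ to $\Sym^2\C^3$ multiplies $\tr Y^2$ by $5$ and $\tr Y^3$ by $7$. Hence $|P\tau_YP|^2=\frac{7^2}{5^3}\cdot\frac{10}3$ and $K-2n\ge\frac{211}{50}$. So all these spaces are stable.

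\subsection{The remaining orthogonal spaces}

These are the spaces $\SO(n)/H$, $n\ge9$, where $\R^n$ is the isotropy representation of an irreducible symmetric space $L/H$ from the following list. We put $\kappa=k/n$.
\begin{itemize}
\item The simple Lie groups of dimension $n\ge10$, where $\kappa=1$.
\item $\SU(r)/\SO(r)$, $r\ge5$, and $\SU(2r)/\Sp(r)$, $r\ge3$, where $\kappa=\frac r{r+2}$ and $\frac r{r-1}$.
\item $\Ff/\Spin(9)$, $\E_6/\Ff$, $\E_6/\Sp(4)$, $\E_7/\SU(8)$ and $\E_8/\Spin(16)$.
\item $\SO(2r)/\SO(r)^2$, $r\ge3$, and $\Sp(2r)/\Sp(r)^2$, $r\ge2$, where $\kappa=1-\frac1r$ and $1+\frac1{2r}$. These give the two isotropy reducible families.
\end{itemize}
In all cases $\kappa\ge\frac23$ and $c=4\kappa$, twice the Casimir constant of $\R^n$ \cite{WZ}. So $\Theta=2n-4+16\kappa$, and Lemma~\ref{plem} gives
\begin{equation}\label{pso}
1-p_S=\frac{4\kappa}{n-1}\Big(1-\frac{2k+n-4}{2(n^2-4)}\Big).
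\end{equation}

The modules $\C^n$, $\Lambda^2$ and $S$ are not spherical. Neither is the spin module, on which $\Cas^\h$ is a positive scalar \cite{Par}. Comparing with the next smallest Casimir constants, we get
\begin{align}
\Cas_\gamma+\ell&\ge(n-1)+(3n-9)&&\text{for tensor modes }\gamma\ne0,\label{tensor}\\
\Cas_\gamma+\ell&\ge2\cdot\tfrac{n(n-1)}8+n=\tfrac{n(n+3)}4&&\text{for spinorial modes.}\label{spinor}
\end{align}
The constituents of $S\otimes\Sym^2\g$ correspond to partitions of $0$, $2$, $4$ or $6$ with at most five parts. Hence $\ell_S\ge4n-16$. As $S$ has no trivial type, the mode $0$ satisfies $D=W\ge4n-16-\Theta$.

\paragraph{The generic case.}
Suppose that $n\ge4\kappa^2+14\kappa+1$. Then $n>8\kappa+6$, that is, $4n-16>\Theta$. By (\ref{tensor}), (\ref{spinor}) and Table~\ref{tab:sym}, $D>0$ on all modes other than $S$. By (\ref{pso}),
\[(1-p_S)\ell_S>16\kappa-\frac{8\kappa(2\kappa+7)}{n-1}\ge16\kappa-4=\Theta-\mu.\]
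So $D>0$ on the mode $S$ too. This covers all spaces except the eight in Table~\ref{tab:so}.

\paragraph{The eight small cases.}
For the last three rows of Table~\ref{tab:so} we claim that $\ell\ge4n-4$ on the root lattice. The nontrivial modules below this bound are $S$, the constituent $[2,1,1]$ of $\Lambda^2\g$, and some of $\Lambda^2,\Lambda^4,\Lambda^6$. The second is not spherical, because $\h$ and $\m$ are inequivalent and absolutely irreducible. The invariants in $\Lambda^j\R^n$ form $H^j(L/H;\R)$, which vanishes for $j=2,4,6$ when $L/H$ is $\Sp(2)$, $\SU(6)/\Sp(3)$ or $\Ff/\Spin(9)$. This proves the claim.

In each row of the table $2n+(1-p_S)\ell_S+B>\Theta$, which settles the mode $S$. The bound (\ref{spinor}) exceeds $\Theta$ in each row.

The bound (\ref{tensor}) exceeds $\Theta$ in the first five rows. In the last three it improves to $5n-13>\Theta$ unless $V_\gamma=\C^n$. The mode $\C^{16}$ does not occur, as $-\Id\in\Spin(9)$. On $\C^{14}$ we have $B=3$, so $D\ge46+3-48>0$. The mode $\C^{10}=\h_\C$ does not occur either. Indeed, by \cite{Kos} the copies of $\spl(2)$ in its enveloping algebra are generated over the centre by symmetrized elements of degrees $1$ and $3$. These act on $\m$ by skew maps, so $\h\not\subset\Sym^2\m$.

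Next consider the two larger constituents of $\Sym^2\g$. In rows two to five they have $\Cas_\gamma\ge4n-16\ge\Theta$. In the last three rows $\Cas_\gamma+\eta\ell\ge4n-16+8\kappa\ge\Theta$, and $B>0$. In the first row the largest constituent has $\Cas_\gamma=32>\Theta$. For $\Lambda^4\C^9$ we have $\ell\ge20$, since $\Lambda^3$ is not spherical, and $1-p_\gamma\ge\frac5{18}$ by Lemma~\ref{plem}(b). So $D\ge20+\frac{50}9-\frac{74}3>0$.

The mode $0$ occurs only for $\SO(3)^2$ and $\Sp(2)^2$. The first space is $G$-stable by \cite{LL}. For the second we have $W\ge4n-16-\Theta=0$ on invariant tensors, with equality only on invariant $4$-forms that lie in $\Sym^2\m$. The invariant $4$-forms on the quaternionic Grassmannian are the multiples of a Chern--Weil form, which is the projection to $\Lambda^4$ of an element of $\Sym^2\h$. Such a form is not orthogonal to $\Sym^2\h$, so equality cannot occur. Thus all spaces of this subsection are stable.

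\section{The exceptional groups and the remaining spaces}\label{sec:exc}

The round sphere $\Gt/\SU(3)$ is excluded by hypothesis. For $\E_6/\SU(3)$ and $\E_7/\SU(3)$ we have $c=\frac83$ and $\frac{16}7$. So $\Theta<\mu$ and $W>0$, and these two spaces are stable.

\paragraph{Two $3$-symmetric spaces.}
On $\SO(8)/\SU(3)$ and $\Ff/\SU(3)^2$ we have $c=4$ and $6$, and $N=3c$. There is an invariant complex structure $I$ on $\m$ that anticommutes with all $\A_X$. The $(1,0)$-part of $\m$ is $10$ and $(3,6)$ respectively. Decomposing $\Sym^2_0\m$, one finds a single copy $U$ of $8$, respectively $(1,8)$, on which $B=c/2$. On all other types $B\ge\frac{16}3$, respectively $B\ge6$. There $3B>\Theta-\mu$, and hence $W>0$.

The module $U$ consists of the maps $IZ$, where $Z$ is the action on $\m$ of an element of an ideal $\su(3)\subset\h$. We have $[\A_X,IZ]=-I(\A_XZ+Z\A_X)$ and $[Z,\A_X]=\A_{ZX}$. The parallelogram identity gives $\A^*\A=4\alpha-\alpha=3c$ on $U$, so $W|_U=0$. The elements of $U$ commute with $I$, while those of $\A_XU$ anticommute with it. By Lemma~\ref{formulae}, $\sigma(F)=2(\Cas_\gamma-c)|F|^2$ for tt-coefficients with values in $U$. Nontrivial modules have $\Cas_\gamma\ge7$, respectively $12$, so both spaces are stable.

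\paragraph{The spaces of Table~\ref{tab:exc}.}
This table contains the remaining isotropy irreducible spaces, together with $\E_6/\SU(2)\SO(6)$. We show that $D>0$ on all modes $\gamma\ne0$.

We first justify the bounds on $\ell$, which refer to modes in the root lattice. For $\E_6,\E_7,\E_8$, the only nontrivial root lattice module with Casimir constant below $\mu$ is $\g$, which is not spherical. For $\Ff/\SO(3)\Gt$ we have $26=(5,1)\oplus(3,7)$, so $26$, $52$ and $273\subset\Lambda^2 26$ are not spherical. For $\Gt/\SO(3)$, the module $7$ stays irreducible and $14=3\oplus11$. So $7$, $14$, $27$, $64\subset7\otimes14$ and $77\subset\Lambda^214$ are not spherical.

Each row satisfies
\[\mu+(1-p_S)\ell+B>\Theta,\qquad2N+4+\eta\ell>\Theta,\qquad N+\ell>\Theta,\]
where $p_S$ comes from Lemma~\ref{plem}(c). This settles the constituents of $\Sym^2\g$ and all other root lattice modes with $\Cas_\gamma\ge N$. The mode $7$ of $\Gt$ has $\ell>\Theta$. Modes outside the root lattice can occur only for $\E_6/\Gt$ and $\E_6/\SU(2)\SO(6)$, since in the other cases $H$ contains the centre of $G$. In these two cases $27$ is not spherical, so $\Cas_\gamma+\ell\ge\frac{52}3+\frac{100}3>\Theta$.

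There remains the mode $26$ of $\Ff/\SO(3)\Gt$, with $\Cas_\gamma=12$. Write $F=F_1+F_2$ according to the types $(5,1)$ and $(3,7)$, on which $B=\frac32$ and $\frac92$. On coefficients $26\le\widehat C\le56$, where the upper bound comes from the Cartan product. So $\|F\|_*^2:=\langle(\widehat C-26)F,F\rangle$ defines a seminorm, and by (\ref{two})
\[\langle DF,F\rangle=\|F\|_*^2-\tfrac12|F_1|^2+\tfrac52|F_2|^2.\]
As $\Gt$ acts trivially on $(5,1)$ and has no invariants in $\m=(5,7)$, we have $\langle\X F_1,F_1\rangle=0$. Thus (\ref{two}) and $K\ge26$ give
\[9|F_1|^2\le\|F_1\|_*^2\le\big(\|F\|_*+\sqrt{30}\,|F_2|\big)^2\le13\big(\|F\|_*^2+\tfrac52|F_2|^2\big).\]
Since $\frac9{13}>\frac12$, it follows that $D>0$.

\paragraph{Proof of Theorem~\ref{main}.}
Part (i) was proved in Section~\ref{sec:nonsimple}. The cases treated so far exhaust the isotropy irreducible spaces (see \cite{Wolf} and the tables in \cite{LT}), which proves (ii).

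For (iii) we use the following results of \cite{LL}, which incorporate \cite{L1,L2,L3}. Every space of Wang and Ziller that is not named in (iii) is $G$-unstable. The spaces $\SO(2r)/T^r$, $r\ge4$, and $\E_6/\SU(2)\SO(6)$ are $G$-neutrally stable. The other spaces named in (iii) are $G$-stable, except that this is left open for $\SO(4r^2)/\Sp(r)^2$, $\E_6/\SO(3)^3$ and $\E_8/\SO(9)$.

The two stable families and $\E_6/\SU(2)\SO(6)$ were dealt with above. For the other spaces we show that $W>0$ on all nontrivial types, using $W\ge3B-(\Theta-\mu)$. The relevant values are
\[\renewcommand{\arraystretch}{1.2}
\begin{array}{c|ccccc}
&\SO(2r)/T^r&\E_7/\SU(2)^7&\E_7/\PSO(8)&\E_8/\SU(5)^2&\E_8/\Spin(8)^2\\\hline
c&2&6&8&12&14\\
\Theta-\mu&4&4&12&12&20\\
B\ge&2&\frac32&6&\frac{24}5&7
\end{array}\]
In all remaining cases $\Theta\le\mu$. Indeed $c=2$ for the full flag manifolds, $c=3$ for $\E_6/\SO(3)^3$, and $c=9$ for $\E_8/\SO(9)$ and $\E_8/\Spin(9)$. The other quotients of $\E_8$ have $k\le32$, so that $c\le Nk/\dim\m<9$.

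On the trivial type, $W$ coincides with $D$ on invariant tensors. So each $G$-stable space in this list has $W>0$ and is stable. For $\SO(2r)/T^r$ we get $W\ge0$. A tt-coefficient in the kernel of $D$ then has values in the trivial type. Since $\m^H=0$, Lemma~\ref{formulae} gives $0=\sigma(F)=2\Cas_\gamma|F|^2$, so $\gamma=0$.

Finally, $\E_8/\SO(9)$ and $\E_6/\SO(3)^3$ have $\Theta=\mu$. So $W\ge0$, with kernel $S^H\cap\Sym^2\m$. Under $\SU(9)\subset\E_8$ the module $S$ splits into $80$, $1215$, and $240$, $1050$ with their duals. None of these has a highest weight divisible by $2$, so none has an $\SO(9)$-invariant by the Cartan--Helgason theorem. For $\E_6$ we have $S\subset\operatorname{End}(27)$, and $27$ is a sum of three inequivalent irreducible modules under both $\SO(3)^3$ and $\SU(3)^3$. Thus an element of $S^H$ is $\SU(3)^3$-invariant. If it vanishes on $\h$, it vanishes on $\su(3)^3$. Being trace-free, it then also vanishes on the irreducible complement. So $W>0$ in both cases.\qed

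\begin{rem}
Theorem~\ref{main} concerns the second variation. We do not decide whether the infinitesimal Einstein deformations of $\Sp(10)/\SU(6)$ are integrable, or whether this metric is a local maximum among metrics of constant scalar curvature and fixed volume. For $\SO(2r)/T^r$ it is known that the metric is not a local maximum \cite{L3}.
\end{rem}

\begin{table}[p]
\centering\renewcommand{\arraystretch}{1.15}
\begin{tabular}{c|c|c|c}
$\g$&$N$&$S$&nonzero Casimir constants on $\Sym^2\g$\\\hline
$\su(n)$, $n\ge4$&$2n$&$\g$&$2n,\ 4n-4,\ 4n+4$\\
$\so(n)$, $n\ge8$&$2n-4$&$\Sym^2_0\C^n$&$2n,\ 4n-16\ (\text{on }\Lambda^4),\ 4n-4$\\
$\spl(n)$, $n\ge2$&$2n+2$&$\Lambda^2_0\C^{2n}$&$2n,\ 4n+2,\ 4n+8$\\
$\g_2$&$8$&$27$&$28/3,\ 20$\\
$\mathfrak f_4$&$18$&$324$&$26,\ 40$\\
$\mathfrak e_6$&$24$&$650$&$36,\ 52$\\
$\mathfrak e_7$&$36$&$1539$&$56,\ 76$\\
$\mathfrak e_8$&$60$&$3875$&$96,\ 124$
\end{tabular}
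\caption{The module $\Sym^2\g$. The first constant in each row is $\mu$.}\label{tab:sym}
\end{table}

\begin{table}[p]
\centering\renewcommand{\arraystretch}{1.15}
\begin{tabular}{c|c|c|c|c|c|c|c}
&$k$&$C_\h$&$c$&$b$&$p'$&$p''/p$&$D$\\\hline
$\Sp(2)/\SU(2)$&$3$&$2/5$&$12/5$&$6/5$&$4/25$&$1/2$&$-16/5$\\
$\Sp(7)/\Sp(3)$&$21$&$8/5$&$18/5$&$14/5$&$3/50$&$14/33$&$-4/5$\\
$\Sp(10)/\SU(6)$&$35$&$2$&$4$&$10/3$&$4/99$&$5/14$&$0$\\
$\Sp(16)/\Spin(12)$&$66$&$5/2$&$9/2$&$4$&$3/136$&$4/15$&$1$\\
$\Sp(28)/\E_7$&$133$&$3$&$5$&$14/3$&$5/522$&$7/40$&$2$
\end{tabular}
\caption{The value (\ref{Dsp}) of $D$ on the mode $S$.}\label{tab:sp}
\end{table}

\begin{table}[p]
\centering\renewcommand{\arraystretch}{1.15}
\begin{tabular}{c|c|c|c|c|c}
&$\kappa$&$\Theta$&$1-p_S$&$\ell_S\ge$&$B\ge$\\\hline
$\SO(9)/\SO(3)^2$&$2/3$&$74/3$&$137/462$&$20$&$4/3$\\
$\SO(14)/\Gt$&$1$&$40$&$173/624$&$40$&$7/3$\\
$\SO(15)/\SU(4)$&$1$&$42$&$401/1547$&$44$&$2$\\
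$\SO(16)/\Sp(2)^2$&$5/4$&$48$&$113/378$&$48$&$2$\\
$\SO(26)/\Ff$&$2$&$80$&$29/100$&$88$&$4$\\\hline
$\SO(10)/\Sp(2)$&$1$&$32$&$83/216$&$36$&$4/3$\\
$\SO(14)/\Sp(3)$&$3/2$&$48$&$83/208$&$52$&$3$\\
$\SO(16)/\Spin(9)$&$9/4$&$64$&$1/2$&$60$&$4$
\end{tabular}
\caption{The small orthogonal spaces. The last column refers to the types of $S$.}\label{tab:so}
\end{table}

\begin{table}[p]
\centering\renewcommand{\arraystretch}{1.15}
\begin{tabular}{c|c|c|c|c|c|c}
&$\dim\m$&$c$&$\Theta$&$\ell\ge$&$p_S\le$&$B\ge$\\\hline
$\Gt/\SO(3)$&$11$&$15/7$&$116/7$&$20$&$0.639$&$1/7$\\
$\Ff/\SO(3)\Gt$&$35$&$11/2$&$40$&$26$&$0.454$&$0$\\
$\E_6/\Gt$&$64$&$14/3$&$128/3$&$36$&$0.677$&$0$\\
$\E_6/\SU(2)\SO(6)$&$60$&$6$&$48$&$36$&$0.597$&$0$\\
$\E_6/\SU(3)\Gt$&$56$&$7$&$52$&$36$&$0.519$&$0$\\
$\E_6/\SU(3)^3$&$54$&$8$&$56$&$36$&$0.485$&$8/3$\\
$\E_7/\Gt\Sp(3)$&$98$&$10$&$76$&$56$&$0.546$&$0$\\
$\E_7/\SU(3)\SU(6)$&$90$&$12$&$84$&$56$&$0.461$&$0$\\
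$\E_7/\SU(2)\Ff$&$78$&$40/3$&$268/3$&$56$&$0.342$&$0$\\
$\E_8/\Gt\Ff$&$182$&$16$&$124$&$96$&$0.540$&$0$\\
$\E_8/\SU(9)$&$168$&$20$&$140$&$96$&$0.461$&$0$\\
$\E_8/\SU(3)\E_6$&$162$&$20$&$140$&$96$&$0.427$&$0$
\end{tabular}
\caption{Data for Proposition~\ref{key} on exceptional spaces. The two positive bounds on $B$ hold on every nontrivial type.}\label{tab:exc}
\end{table}

\clearpage
\end{document}
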